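# Full extremal process, cluster law and freezing for log-correlated Gaussian fields in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the full extremal process of log-correlated Gaussian fields on $\mathbb Z^d$, $d\ge1$, under the covariance assumptions that Ding, Roy and Zeitouni used for the maximum. The limit is a Cox process with independent clusters. Its intensity is an explicit multiple of a critical multiplicative chaos, and the clusters follow the law of a pinned Gaussian field conditioned to stay non-negative. Freezing at every supercritical temperature follows. These results extend theorems of Biskup and Louidor on the planar discrete Gaussian Free Field and answer a question they raised. The proofs use neither a Markov property nor correlation inequalities of FKG type.

## 1. Introduction

A centered Gaussian field $\{h_v\}$ on a region of diameter $N$ in $\mathbb Z^d$ is *log-correlated* if $\mathrm{Cov}(h_v,h_w)=\log N-\log_+|v-w|+O(1)$ in the bulk. Its maximum lies near
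$$m_N:=\alpha\log N-\frac3{2\alpha}\log\log N,\qquad \alpha:=\sqrt{2d}.$$
The best understood example is the suitably normalized planar discrete Gaussian Free Field (DGFF). Bramson, Ding and Zeitouni [BDZ] proved that its centered maximum converges in law, and Biskup and Louidor [BL1, BL2] found the limit of its high local maxima. Writing $\Lambda_r:=\{z\in\mathbb Z^d:|z|\le r\}$, the shape of the field around these maxima is recorded by
$$\eta_{N,r}:=\sum_v 1_{\{h_v=\max_{v+\Lambda_r}h\}}\,\delta_{v/N}\otimes\delta_{h_v-m_N}\otimes\delta_{\{h_v-h_{v+z}\,:\,z\in\mathbb Z^d\}}.$$
The main theorem of Biskup and Louidor [BL, Theorem 2.1] states that, for the DGFF and any $r_N\to\infty$ with $r_N/N\to0$,
$$\eta_{N,r_N}\ \xrightarrow{\ \rm law\ }\ \mathrm{PPP}\bigl(Z(dx)\otimes e^{-\alpha h}dh\otimes\nu(d\phi)\bigr),\tag{1.1}$$
where $Z$ is a random measure and the *cluster law* $\nu$ is deterministic. Their proof relies on the Gibbs–Markov and FKG properties. In [BL, Section 2.5] they ask what holds for general log-correlated fields.

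Several partial answers are known.

- Ding, Roy and Zeitouni [DRZ] proved convergence of the maximum from covariance assumptions alone, and proposed the extremal process as a further problem. Schweiger and Zeitouni [SZ] extended this convergence to random environments.
- Ganguly and Nam [GN] obtained level-set bounds and Poisson–Dirichlet statistics for general fields.
- Ge, Li and Zhao [GLZ] proved the Cox limit for the local maxima of the four-dimensional membrane model. They do not obtain the clusters or identify $Z$.
- For $\star$-scale invariant fields in the continuum, the maximum, the glassy phase and the shape near maxima are treated in [Mad], [MRV] and [BH1]. Bertacco and Hairer [BH2] extend the glassy phase to mollified fields.

The purpose of this paper is to prove (1.1) in every dimension under the assumptions of [DRZ], and to identify $Z$ and $\nu$.

## 2. Main results

### 2.1 Full extremal process

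Let $D\subset\mathbb R^d$ be open. For compact $U\subset D$ put $U_N:=NU\cap\mathbb Z^d$. For each $N$ let $h=h^N$ be a centered Gaussian field on a finite set $D_N\subset\mathbb Z^d$, extended by zero. We assume that there are a continuous $\mathfrak s:D\to\mathbb R$, a function $\mathfrak a:\mathbb Z^d\to\mathbb R$ with $\mathfrak a(0)=0$, and a kernel $\mathfrak C$ on $D\times D$ that is continuous off the diagonal, such that for every compact $U\subset D$, as $N\to\infty$:

- **(H1)** $\mathrm{Cov}(h_v,h_w)=\log N-\log_+|v-w|+O(1)$, uniformly in $v,w\in U_N$.
- **(H2)** For each $z$, $\mathrm{Cov}(h_v,h_{v+z})=\log N+\mathfrak s(v/N)-\mathfrak a(z)+o(1)$, uniformly in $v\in U_N$.
- **(H3)** For each $\epsilon>0$, $\mathrm{Cov}(h_v,h_w)=\mathfrak C(v/N,w/N)+o(1)$, uniformly in $v,w\in U_N$ with $|v-w|\ge\epsilon N$.

For a cube these are assumptions (A.1)–(A.3) of [DRZ]. They hold for the DGFF in the domains of [BL], by [BL, Appendix B], and for the four-dimensional membrane model, by [Sch].

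Convergence in law of point measures will mean convergence in law of the integrals $\langle\eta,g\rangle$, for all bounded continuous $g$ vanishing outside a set $U\times[-\lambda,\infty)\times\mathbb R^{\mathbb Z^d}$ with $U\subset D$ compact.

**Theorem 2.1 (Full scaling limit).** *Assume (H1)–(H3). There are a constant $c_\star\in(0,\infty)$ and a probability measure $\nu$ on $[0,\infty)^{\mathbb Z^d}$, both depending only on $\mathfrak a$, and a random Radon measure $M^{\mathfrak C}$ on $D$ with full support, whose law depends only on $\mathfrak C$, such that (1.1) holds for all $r_N\to\infty$ with $r_N/N\to0$, with*
$$Z(dx)=c_\star\,e^{d\,\mathfrak s(x)}M^{\mathfrak C}(dx).$$

**Corollary 2.2 (Cluster process).** *Let $(x_i,h_i,\phi^i)$ enumerate the points of the limit in (1.1). Let $f\ge0$ be continuous on $D\times\mathbb R$, compactly supported in $x$, and such that $f(x,h)\le Ce^{\beta h}$ for some $\beta>\alpha$. Then*
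$$\sum_vf(v/N,h_v-m_N)\ \xrightarrow{\ \rm law\ }\ \sum_i\sum_{z\in\mathbb Z^d}f(x_i,h_i-\phi^i_z)<\infty .$$

By (H2), the increments $h_v-h_{v+\cdot}$ converge in law to a centered Gaussian field $W^0$ with covariance $\mathfrak a(z)+\mathfrak a(z')-\mathfrak a(z-z')$. By (H1), $\mathfrak a(z)=\log_+|z|+O(1)$. Since $\sqrt{\mathfrak a}$ is subadditive and $\mathfrak a(z)\to\infty$, we have $\mathfrak a>0$ off the origin. Set $W:=W^0+\alpha\mathfrak a$.

**Theorem 2.3 (Cluster law).** *For every bounded continuous $F$ on $\mathbb R^{\mathbb Z^d}$,*
$$\sqrt{\log r}\ E\bigl[F(W);\,W\ge0\text{ on }\Lambda_r\bigr]\ \underset{r\to\infty}\longrightarrow\ c_\star\,E_\nu F .$$
*Thus $\nu$ is the limit of the law of $W$ conditioned to be non-negative on $\Lambda_r$, and the conditioning event has probability $\sim c_\star/\sqrt{\log r}$. Moreover, $\nu$-a.s., $\phi_0=0$ and $\phi_z>0$ for all $z\neq0$.*

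For the DGFF, Theorems 2.1 and 2.3 reduce to [BL, Theorems 2.1, 2.3 and 2.4].

### 2.2 The intensity measure

Fix a smooth, radial, radially non-increasing, positive-definite function $\mathsf k$ supported in the unit ball, with $\mathsf k(0)=1$. The *reference field* $X$ is the continuous centered Gaussian process with
$$\mathrm{Cov}\bigl(X_s(x),X_t(x')\bigr)=\int_0^{s\wedge t}\mathsf k\bigl(e^u(x-x')\bigr)\,du .$$
Its derivative martingale $M'_s(dx):=(\alpha s-X_s(x))e^{\alpha X_s(x)-ds}\,dx$ converges to a measure $M$ (Lemma A.3).

An *approximating sequence* on a compact $U\subset D$ is a sequence of continuous centered Gaussian fields $\Phi_k$ on $U$, independent of $X$, whose covariances equal $-\log(|x-x'|\vee e^{-k})+O(1)$ and converge to $\mathfrak C$ uniformly away from the diagonal. By (H1) and (H3), $\mathfrak C$ is the covariance of a generalized Gaussian field. Mollifying that field at scale $e^{-k}$ gives such a sequence. Define
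$$M_k^\Phi(dx):=\exp\bigl\{\alpha(\Phi_k(x)-X_k(x))-d(\mathrm{Var}\,\Phi_k(x)-k)\bigr\}\,M(dx).$$

**Theorem 2.4 (Intensity measure).** *For every approximating sequence, $M_k^\Phi\to M^{\mathfrak C}$ in law, vaguely on the interior of $U$. If $\mathfrak C(x,x')+\log|x-x'|$ extends smoothly to $D\times D$, then $M^{\mathfrak C}$ has the law of the critical Gaussian multiplicative chaos with kernel $\mathfrak C$, normalized as in Lemma A.5.*

### 2.3 Freezing

**Corollary 2.5 (Freezing).** *For every $\beta>\alpha$ the constant*
$$c(\beta):=\alpha^{-1}\Gamma(1-\alpha/\beta)\,E_\nu\Bigl[\Bigl(\sum_ze^{-\beta\phi_z}\Bigr)^{\alpha/\beta}\Bigr]$$
*is finite. For all non-negative $\psi\in C_c(D)$ and $y\in\mathbb R$,*
$$E\exp\Bigl\{-\sum_v\psi(v/N)e^{\beta(h_v-m_N-y)}\Bigr\}\longrightarrow E\exp\Bigl\{-c(\beta)e^{-\alpha y}\int\psi^{\alpha/\beta}\,dZ\Bigr\}.$$

### 2.4 Heuristics and outline

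Two high points are either at bounded distance or macroscopically far apart. In a Gaussian interpolation, covariance errors at intermediate distances should therefore be invisible. Section 4 proves this, and so lets us replace $h$ by the reference field plus independent copies of $W^0$ in blocks of side $L$.

Section 3 gives a law of large numbers for the points of the reference field at depth of order $\sqrt{\log L}$. It makes the block maxima a Cox process with a deterministic shape law. In Section 5 we note that $h$ does not depend on $L$. This forces the shape laws to converge, and varying $\log L/\log N$ identifies their limit. Section 6 proves the remaining statements. Appendix A states the results we quote.

Several ideas are borrowed.

- Three-scale approximations come from [BDZ, DRZ], and the trade of variance against height from [BL1, DRZ].
- The comparison of sums over pairs is from [DZ].
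- Gaussian interpolation goes back to Slepian and Kahane; see [JS] for its use in critical chaos.
- Proposition 3.2 is a truncated second-moment argument in the tradition of [AS, DRSV2], and is related to the level-set theorems of [CHL, BGL].
- The tilt in (5.2) is familiar from Pickands constants [DY].
- The kernel decomposition in Section 6 follows [JSW].

### 2.5 Connections and open questions

Our hypotheses concern only the interior of $D$, and so do our conclusions. We obtain no rate of convergence and no analogue of the local limit theorem of [BL]. The random environments of [SZ] are not covered, since (H1) and (H2) fail there. It would be interesting to find their cluster law.

## 3. Level sets of the reference field

Constants may depend on a fixed compact set $U$. Let $\mathcal F_u$ be generated by $(X_{u'})_{u'\le u}$ and the fields $\Phi_k$.

### 3.1 Barrier estimates

For $t\ge e$ and $0\le u\le t$, set
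$$\alpha_t:=\alpha-\frac{3}{2\alpha}\frac{\log t}t,\qquad S_u(x):=\alpha_tu-X_u(x),\qquad\zeta(u):=u^{1/10},\qquad\zeta_t(u):=\zeta(u\wedge(t-u)).$$
Then $S_t(x)=m_{e^t}-X_t(x)$, and $S(x)$ is a Brownian motion with drift $\alpha_t$. On paths going from $\sigma$ to $y$ in time $T\le t$, its density with respect to driftless Brownian motion is
$$e^{\alpha_t(y-\sigma)}\,e^{-dT}\,t^{3T/(2t)}\,e^{-(\alpha-\alpha_t)^2T/2}.\tag{3.1}$$
The last factor is at most one and tends to one as $t\to\infty$. We also use $t^{T/t}\le T\vee e$. Define
$$\mathcal A_q:=\{S_u(x)\ge-q-\zeta_t(u)\text{ for all }u\le t,\ x\in U\}.$$

**Lemma 3.1.** *Uniformly in $t\ge e$ and $x\in U$, we have $P(\mathcal A_q^c)\le Ce^{-cq}$ and*
$$P\bigl(S_t(x)\in dy;\mathcal A_q\bigr)\le C_q\,e^{-dt}(1+|y|)e^{\alpha y}1_{\{y\ge-q\}}\,dy .$$

*Proof.* Stop $X$ when its maximum over $U$ first reaches a given level. The later increment at the maximizer is symmetric. Hence Lemma A.1 gives, for integer $j\ge1$ and $y\ge0$,
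$$P\Bigl(\sup_{u\le j}\max_UX_u\ge m_{e^j}+y\Bigr)\le Ce^{-cy}.$$
Since $t^{u/t}\le u\vee e$, we have $\alpha_tu\ge m_{e^j}-C$ for $u\in[j-1,j]\cap[0,t]$. A union bound over $j$ proves the first claim. The second follows from (3.1) and Lemma A.4 with endpoints $q+1$ and $y+q+1$. ∎

### 3.2 A law of large numbers

For a constant $c>0$, which we may decrease when convenient, put
$$\bar\Psi_\ell(y):=\ell^{-3/2}(|y|+\log\ell)\,e^{-\alpha y-cy_+^2/\ell}.\tag{3.2}$$
A bounded shift of $y$ increases this by at most a constant factor, after halving $c$.

**Proposition 3.2.** *Let $t,\ell\to\infty$ along a sequence with $\ell=O(t)$, and fix $k$. Let $\Psi=\Psi_{t,\ell}(x,y)\ge0$ be $\mathcal F_k$-measurable and vanish for $x\notin U$. Suppose that $\Psi(x,y)\le\Xi\,\bar\Psi_\ell(y)$ for a fixed finite $\mathcal F_k$-measurable $\Xi$. Suppose also that, a.s.,*
$$I_\Psi(x):=\sqrt{2/\pi}\int_0^\infty y\,e^{\alpha y-y^2/(2t)}\,\Psi(x,y)\,dy$$
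*converges uniformly on $\mathbb R^d$ to a continuous function $I$. Then*
$$\Sigma:=\sum_{x\in e^{-t}\mathbb Z^d}\Psi(x,S_t(x))\longrightarrow\int I\,dM\quad\text{in probability.}$$

*Proof.* By truncation we may take $\Xi$ constant. Fix $q$, $\epsilon$ and $s\ge k$. Put
$$J:=[\epsilon\sqrt\ell,\sqrt\ell/\epsilon],\qquad T:=t-s,\qquad\sigma(x):=\alpha s-X_s(x),$$
so that $S_s-\sigma\to0$ uniformly. Let $\Sigma^+$, respectively $\Sigma^-$, be the part of $\Sigma$ coming from those $x$ with $S_t(x)\in J$, $\sigma(x)\ge s^{1/5}$, and
$$S_u(x)\ge\zeta_t(u),\quad\text{respectively}\quad S_u(x)\ge-q-\zeta_t(u),\qquad u\in[s,t].$$
We take limits along the sequence first, and then let $s\to\infty$, $\epsilon\to0$ and $q\to\infty$. We will use $\zeta_t(s+u)\le\zeta(s)+\zeta_T(u)$.

*Step 1: truncation.* On $\mathcal A_q$, the difference $\Sigma-\Sigma^-$ consists of two kinds of terms. By Lemma 3.1, those with $S_t\notin J$ have expectation at most
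$$C_q\int_{[-q,\infty)\setminus J}(1+|y|)e^{\alpha y}\bar\Psi_\ell(y)\,dy,$$
whose limit superior is $o_\epsilon(1)$.

The other terms have $S_t\in J$ and $-q-\zeta(s)\le S_s\le s^{1/5}$. Apply (3.1) and Lemma A.4 on $[s,t]$, and (3.1) on $[0,s]$. The limit superior of their expectation is then at most $C(s^{1/5}+q)^2/\sqrt s$, which tends to zero.

*Step 2: conditional means.* Given $\mathcal F_s$, the driftless transition densities under the two barrier constraints both lie between
$$p_T^+\bigl(S_s-\zeta(s),\,y-\zeta(s)\bigr)\quad\text{and}\quad p_T^-\bigl(S_s+q+\zeta(s),\,y+q+\zeta(s)\bigr),$$
in the notation of Lemma A.4. For $y\in J$ and $\sigma\ge s^{1/5}$, that lemma shows that both bounds equal
$$\sqrt{2/\pi}\,\sigma y\,T^{-3/2}\bigl(e^{-y^2/(2t)}+o_s(1)+o(1)\bigr).$$
Here $o_s(1)$ has a deterministic bound, and $o(1)$ is uniform because $\sigma$ is a.s. bounded on $U$.

Let $M_s^\circ:=1_{\{\sigma\ge s^{1/5}\}}M'_s$. Multiplying by (3.1) and passing to the limit in the Riemann sum over $x$ gives
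$$\limsup\Bigl|E(\Sigma^\pm\mid\mathcal F_s)-\int I\,dM_s^\circ\Bigr|\le\bigl(o_s(1)+o_\epsilon(1)\bigr)M_s^\circ(U).\tag{3.3}$$
(The closed set $\{\sigma=s^{1/5}\}$ is a.s. Lebesgue-null, and we may assume that $U$ is a cube.)

The expected $|M_s'|$-mass of $U\cap\{|\sigma|<s^{1/5}\}$ is $O(s^{-1/10})$. By Lemma A.1, $U\cap\{\sigma\le-s^{1/5}\}$ is empty with probability tending to one. Hence $M_s^\circ(U)$ is tight and $\int I\,dM_s^\circ\to\int I\,dM$ in probability. Since $\Sigma^+\le\Sigma^-$, the bound (3.3) and Markov's inequality show that $\Sigma^--\Sigma^+$ is negligible.

*Step 3: conditional variance.* The terms of $\Sigma^+$ at distance at least $e^{-s}$ are uncorrelated given $\mathcal F_s$. Let $|x-x'|=e^{-u}$ with $s<u\le t$. The increments of $S(x')$ after time $u$ are independent of $\mathcal F_u$ and of $S(x)$.

On $J$ we have $\Psi\le C_\epsilon\ell^{-1}e^{-\alpha y}$. By (3.1), the conditional expectation of the term at $x'$, given $\mathcal F_u$ and $S(x)$, is therefore at most
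$$C_\epsilon\,\ell^{-1}e^{-d(t-u)}\,t^{3(t-u)/(2t)}\sup_{b\ge\zeta_t(u)}e^{-\alpha_tb}\,P^b\bigl(B_{t-u}\in J,\ B\ge0\text{ on }[0,t-u]\bigr),$$
where $B$ is a standard Brownian motion started at $b$.

For $u\le t/2$, the reflection principle bounds the probability by $C_\epsilon b\,\ell\,t^{-3/2}$. The whole expression is then at most $C_\epsilon e^{-d(t-u)}e^{-\zeta(u)}$. For $u>t/2$ we bound the probability by one, and obtain
$$C_\epsilon\ell^{-1}e^{-d(t-u)}\bigl((t-u)\vee e\bigr)^{3/2}e^{-\zeta(t-u)}.$$
At most $Ce^{d(t-i)}$ points $x'$ have $u\in[i,i+1]$, and each term of $\Sigma^+$ is at most $C_\epsilon/\ell$. Therefore
$$\mathrm{Var}(\Sigma^+\mid\mathcal F_s)\le C_\epsilon\Bigl(\ell^{-1}+\sum_{i\ge s-1}e^{-\zeta(i)}\Bigr)E(\Sigma^+\mid\mathcal F_s).$$
Chebyshev's inequality and Steps 1–2 finish the proof. ∎

## 4. A comparison principle

Write $n:=\log N$. Let $\mathcal L_N(K)$ be the class of centered Gaussian fields, indexed by arbitrary subsets $A\subset U_N$, that satisfy
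$$\bigl|\mathrm{Cov}(h_v,h_w)-n+\log_+|v-w|\bigr|\le K,\qquad v,w\in A.$$

### 4.1 Uniform estimates

We use Slepian's lemma in the following form. Let $\xi,\xi'$ be centered Gaussian vectors and $\theta\ge0$. Suppose that $\mathrm{Var}\,\xi'_p-\mathrm{Var}\,\xi_p\ge\theta$ for all $p$, and that $\mathrm{Cov}(\xi'_p,\xi'_{p'})-\mathrm{Cov}(\xi_p,\xi_{p'})\le\theta$ for $p\ne p'$. Then, for any thresholds $y_p$,
$$P(\exists p:\xi_p\ge y_p)\le2P(\exists p:\xi_p'\ge y_p).\tag{4.1}$$
To see this, add to each $\xi_p$ the non-negative multiple of one independent standard normal that equalizes the variances. Slepian's lemma then applies, and the added normal is positive with probability $1/2$.

**Lemma 4.1.** *Fix $K$, $\lambda$ and $\beta>\alpha$. Uniformly in $N\ge16$ and $h\in\mathcal L_N(K)$:*

*(a) The sums $\sum_ve^{\beta(h_v-m_N)}$ are tight.*

*(b) $P(\max_{A'}h\ge m_N-\lambda)\to0$ as $|A'|/N^d\to0$.*

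*(c) $P(\exists v,w:\ r<|v-w|<N/r,\ h_v\wedge h_w\ge m_N-\lambda)\to0$ as $r\to\infty$.*

Versions of these for fields on full cubes appear in [DRZ, GN]. We need them on arbitrary subsets.

*Proof.* Let $g_v$ be i.i.d. standard normals. For large $K'$, (4.1) compares $h$ with $X_n(v/N)+K'g_v$. Let $\gamma_v$ be i.i.d. and independent of both fields, and let $\beta'\in(\alpha,\beta)$. Lemma 3.1 with $t=n$ gives
$$P\Bigl(\max_{v\in A'}(h_v+\gamma_v)\ge m_N+y\Bigr)\le Ce^{-cq}+C_q\,|A'|N^{-d}e^{-\beta'y}\,Ee^{\beta'\gamma_0}.$$
Taking $\gamma=0$ proves (b). For (a), let $\beta\gamma_v$ be standard Gumbel. Then $Ee^{\beta'\gamma_0}<\infty$, and the left side equals $1-E\exp\{-\sum_{v\in A'}e^{\beta(h_v-m_N-y)}\}$.

For (c), consider any sequence with $r\to\infty$ and $r^2\le N$. Put $L:=\lfloor r/(2d)\rfloor$, $\ell:=\log L$, $t:=\log(N/L)$ and $Q_L:=[0,L)^d\cap\mathbb Z^d$. Passing to a subsequence, we may assume that $\ell/t$ converges.

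Tile $\mathbb Z^d$ by the blocks $Nx+Q_L$ with $x\in e^{-t}\mathbb Z^d$. On such a block set $h'_v:=X_t(x)+Y^x_{v-Nx}$, where the $Y^x$ are independent copies of $(X_\ell(u/L)+K'g_u)_{u\in Q_L}$. Then $\mathrm{Var}\,h'_v=n+K'^2$. For $v\neq w$,
$$\mathrm{Cov}(h'_v,h'_w)\le n-\log_+|v-w|+C,$$
and a matching lower bound holds when $|v-w|>r$.

Index the sums $h_v+h_w$ and $h'_v+h'_w$ by the unordered pairs appearing in (c). Their variances differ by at least $2K'^2-C$. Distinct pairs share at most one site, so their covariances increase by at most $K'^2+C$. Thus (4.1) applies for large $K'$. It remains to show that, with high probability, no such pair has $h'_v+h'_w\ge2(m_N-\lambda)$.

Given $X$, the blocks are independent. Since $m_N-m_{e^t}-\alpha\ell=O(1)$, Lemma A.2 shows that block $x$ reaches $m_N+y$ with conditional probability at most $C\bar\Psi_\ell(S_t(x)+y)$. By Lemma 3.1, $\max h'-m_N$ is then tight from above. So it suffices to exclude, for each fixed $\lambda'$, two distinct blocks with $|x-x'|\le2/r$ that both reach $m_N-\lambda'$.

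The conditional probability of this is at most $C_{\lambda'}\,\mu\otimes\mu(|x-x'|\le2/r)$, where $\mu:=\sum_x\bar\Psi_\ell(S_t(x))\delta_x$ and both points range over a fixed compact set. By Proposition 3.2, $\mu$ converges vaguely in probability to a multiple of $M$. Since $M$ has no atoms, the bound tends to zero in probability. ∎

### 4.2 Gaussian interpolation

For $h\in\mathcal L_N(K)$ on $A$, define the *normalized field*
$$\hat h_v:=h_v-m_N-\tfrac\alpha2(\mathrm{Var}\,h_v-n).$$
Let $f(x,y)\ge0$, $(x,y)\in U\times\mathbb R^{\Lambda_R}$, be bounded and $C^2$ in $y$, with bounded first and second derivatives. Assume that $f$ vanishes for $y_0\le-\lambda$. Put
$$f[h]:=\sum_{v:\,v+\Lambda_R\subset A}f(v/N,\hat h_{v+\cdot}).$$
For two fields on the same set $A$, let
$$\Delta_r(h^0,h^1):=\max_{|v-w|\le r}\bigl|\mathrm{Var}(h^1_v-h^1_w)-\mathrm{Var}(h^0_v-h^0_w)\bigr|+\max_{|v-w|\ge N/r}\bigl|\mathrm{Cov}(h^1_v,h^1_w)-\mathrm{Cov}(h^0_v,h^0_w)\bigr|.$$

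**Proposition 4.2.** *Given $K$, $f$ and $\epsilon>0$, there are $r$, $\epsilon'>0$ and $N_0$ with the following property. If $N\ge N_0$ and $h^0,h^1\in\mathcal L_N(K)$ satisfy $\Delta_r(h^0,h^1)\le\epsilon'$, then $|Ee^{-f[h^1]}-Ee^{-f[h^0]}|\le\epsilon$.*

*Proof. Step 1: equalizing variances.* Let $s_v:=\mathrm{Var}\,h_v-n=O(1)$ and $\check h_v:=h_v\sqrt{n/(n+s_v)}$. Then
$$\mathrm{Cov}(\check h_v,\check h_w)=\mathrm{Cov}(h_v,h_w)\Bigl(1-\frac{s_v+s_w}{2n}\Bigr)+O(1/n).$$
So $\check h\in\mathcal L_N(K')$ for some $K'=K'(K)$. For fixed $r$, this covariance equals $n-\frac12\mathrm{Var}(h_v-h_w)+o(1)$ when $|v-w|\le r$, and $\mathrm{Cov}(h_v,h_w)+o(1)$ when $|v-w|\ge N/r$. Moreover,
$$\check h_v-m_N-\hat h_v=-\tfrac12s_v(h_v/n-\alpha)+O(|h_v|/n^2).$$

By Lemma 4.1(a), the number of sites contributing to $f[h]$ or $f[\check h]$ is tight, and at these sites $h_v-m_N$ is tight. Increments over distance $R$ have bounded variance, so the largest of them is $O(\sqrt n)$ with high probability. Hence $f[h]-f[\check h]\to0$ in probability, uniformly over the class.

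We may therefore assume that both fields have constant variance $n$. Their covariance difference $\Delta_{vw}$ is then bounded by $2K'$, and it is at most $2\epsilon'$ unless $r<|v-w|<N/r$.

*Step 2: interpolation.* For $y\in\mathbb R^A$ and $\gamma>0$, let
$$\Sigma(y):=\sum_ve^{2\alpha y_v},\qquad F(y):=\exp\Bigl\{-\sum_vf(v/N,y_{v+\cdot})-\gamma\Sigma(y)\Bigr\}.$$
By Lemma 4.1(a), we can fix $\gamma$ so small that $|EF(\hat h^i)-Ee^{-f[h^i]}|\le\epsilon/4$ for $i=0,1$. With $\mu_v:=\sum_{|u-v|\le R}e^{2\alpha y_u}$, the support condition on $f$ gives
$$|\partial_v\partial_wF|\le C\bigl(\mu_v\mu_w+\mu_v1_{\{|v-w|\le2R\}}\bigr)e^{-\gamma\Sigma}.$$
In particular, $\sum_{v,w}|\partial_v\partial_wF|\le C_\gamma$ everywhere.

Take $h^0,h^1$ independent and let $h^\theta:=\sqrt\theta\,h^1+\sqrt{1-\theta}\,h^0$, which lies in $\mathcal L_N(K')$. Gaussian integration by parts gives
$$EF(\hat h^1)-EF(\hat h^0)=\frac12\int_0^1\sum_{v,w}\Delta_{vw}\,E\,\partial_v\partial_wF(\hat h^\theta)\,d\theta .$$
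For large $r$ and $N$, the absolute value of this is at most
$$C_\gamma\epsilon'+C\sup_\theta E\Bigl[e^{-\gamma\Sigma}\sum_{r/2<|u-u'|<2N/r}e^{2\alpha(y_u+y_{u'})}\Bigr],\qquad y=\hat h^\theta.$$

The variable in brackets is bounded by $C_\gamma$. Off the event in Lemma 4.1(c), with parameters $r/2$ and $\lambda'$, every pair has a member with $y_u<-\lambda'$. The variable is then at most $C_\gamma e^{-\alpha\lambda'/2}\sum_ue^{3\alpha y_u/2}$. By Lemma 4.1(a) and (c), the expectation is uniformly small once $\lambda'$ and then $r$ are large. Finally choose $\epsilon'$ small. ∎

## 5. Limit extremal process

### 5.1 The tilted law of one block

Let $\ell:=\log L$, and for $v\in\mathbb Z^d$ define
$$Y_v:=W^0_v-L^{-d}\sum_{u\in Q_L}W^0_u,\qquad\hat Y_v:=Y_v-\tfrac\alpha2(\mathrm{Var}\,Y_v+\ell).$$
For $v$ within distance $L$ of $Q_L$, the average of $\mathfrak a(v-u)$ over $u\in Q_L$ is $\ell+O(1)$. For such $v,w$ it follows that
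$$\mathrm{Cov}(Y_v,Y_w)=\ell-\log_+|v-w|+O(1),\qquad\tfrac12\mathrm{Var}(Y_v-Y_w)=\mathfrak a(v-w).$$

Let $v^*$ be the a.s. unique maximizer of $\hat Y$ on $Q_L$. Put $Y^*:=\hat Y_{v^*}$ and $\Theta:=Y^*-\hat Y_{v^*+\cdot}$. By Lemma A.2,
$$P(Y^*\ge y)\le C\bar\Psi_\ell(y),\qquad y\in\mathbb R.\tag{5.1}$$
Define a finite measure on $\mathbb R\times\mathbb R^{\mathbb Z^d}$ by
$$\pi_L(ds,d\phi):=\sqrt\ell\ E\bigl[e^{\alpha Y^*};\,Y^*/\sqrt\ell\in ds,\ \Theta\in d\phi\bigr].$$
The variable $L^de^{\alpha\hat Y_v}$ has mean one. Under the tilt by it, the Cameron–Martin formula shows that $\hat Y_v-\hat Y_{v+\cdot}$ has the law of $W$. Decomposing according to $v^*$ yields
$$\int F(\phi)\,d\pi_L=\frac{\sqrt\ell}{L^d}\sum_{v\in Q_L}E\bigl[F(W);\,W\ge0\text{ on }Q_L-v\bigr].\tag{5.2}$$

**Lemma 5.1.** *As $L\to\infty$:*

*(a) The integrals $\int(1+s_+^2)\,d\pi_L$ stay bounded, and every sequence of $\pi_L$ has a weakly convergent subsequence.*

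*(b) The sites within distance $\delta L$ of $Q_L^c$ contribute at most $C\delta\|F\|_\infty$ to (5.2).*

*(c) Every limit point $\pi$ is carried by $\{s>0,\ \phi_0=0,\ \phi_z>0\text{ for }z\ne0\}$.*

*Proof.* Sum (5.1) over unit intervals above $-\frac3{2\alpha}\log\ell$, and use $e^{\alpha Y^*}\le\ell^{-3/2}$ below that level. This gives
$$\pi_L(s\ge y)\le Ce^{-cy^2}\quad(y\ge0),\qquad\limsup_L\pi_L(s\le\epsilon)\le C\epsilon^2 .$$
In particular, the total mass is bounded.

For (b), cover the boundary layer by $C\delta^{1-d}$ cubes $Q$ contained in $Q_L$, of side of order $\delta L$. For $v\in Q$, relax the constraint in (5.2) to $Q-v$. The bound on the total mass at scale $\delta L$ shows that each cube contributes at most $C\delta^d$. As a consequence, $\pi_L(\phi_z<0)\to0$ for each $z$.

For fixed $z$, the field $2Y_v-Y_{v+z}$ also satisfies the hypothesis of Lemma A.2. Hence
$$\pi_L(\phi_z>y)\le e^{-\alpha y}\sqrt\ell\ E\exp\Bigl\{\alpha\max_{v\in Q_L}(2\hat Y_v-\hat Y_{v+z})\Bigr\}\le C_ze^{-\alpha y}.$$
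This completes the proof of (a).

It remains to show that $\pi(\phi_z=0)=0$ for $z\ne0$. Let a bar denote the average over $\Lambda_R$, and set
$$\mathfrak b(w):=\mathrm{Cov}(\overline W,W_w)=\frac1{|\Lambda_R|}\sum_{u\in\Lambda_R}\bigl(\mathfrak a(w)+\mathfrak a(u)-\mathfrak a(w-u)\bigr).$$
Uniformly in $R$ and $w\neq0$, we have $\mathfrak b(w)=\log(R\wedge|w|)+O(1)$. Also $\mathfrak b(w)\to\mathfrak a(w)>0$ as $R\to\infty$ for fixed $w\ne0$. So we can fix $R$ with $\mathfrak b>0$ off the origin.

For a finite set $\Lambda$, let $E_0:=\{\phi\ge0\text{ on }\Lambda,\ |\phi_z|<\epsilon,\ |\overline\phi|<y\}$. By the Cameron–Martin formula,
$$P(W\in E_0+\theta\mathfrak b)\ge c_y\,P(W\in E_0),\qquad\theta\in[0,1].$$
These shifted sets lie in $\{\phi\ge0\text{ on }\Lambda\}$, and they are disjoint as $\theta$ runs over multiples of $2\epsilon/\mathfrak b(z)$. Thus $P(W\in E_0)\le C_y\epsilon\,P(W\ge0\text{ on }\Lambda)$, uniformly in $\Lambda$. By (5.2), $\pi(|\phi_z|<\epsilon,|\overline\phi|<y)\le C_y\epsilon$. Let $\epsilon\to0$ and then $y\to\infty$. ∎

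### 5.2 The block model

Call a sequence of pairs $(N,L)$ a *$(\pi,\tau)$-sequence* if $L\to\infty$, $\pi_L\to\pi$ and $\log L/\log(N/L)\to\tau\in[0,\infty)$. Associate with it the finite measure
$$\kappa_{\pi,\tau}(d\phi):=\sqrt{2/\pi}\,(1+\tau)^{3/2}\int_{s>0}s\,e^{-\tau s^2/2}\,\pi(ds,d\phi).\tag{5.3}$$
(In the prefactor $\sqrt{2/\pi}$, the letter $\pi$ is the usual constant.)

Fix a compact $U\subset D$, an approximating sequence on $U$, and $\delta\in(0,1)$. Put $L':=\lceil(1+\delta)L\rceil$ and $t:=\log(N/L')$. Let $A$ be the union of the blocks $B_x:=Nx+Q_L$, $x\in e^{-t}\mathbb Z^d$, that lie in $U_N$. With independent copies $Y^x$ of $Y$, define
$$\xi_v:=\Phi_k(x)+X_t(x)-X_k(x)+Y^x_{v-Nx},\qquad v\in B_x .$$

Distinct blocks are at distance at least $\delta L$. So $|v-w|$ is comparable to $N|x-x'|$ for $v\in B_x$ and $w\in B_{x'}$ with $x\neq x'$. It follows that $\xi\in\mathcal L_N(K_\delta)$, with $K_\delta$ independent of $k$ and $L$.

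For fixed $r$, sites at distance at most $r$ eventually lie in one block, where $\frac12\mathrm{Var}(\xi_v-\xi_w)=\mathfrak a(v-w)$. Sites at distance at least $N/r$ have the covariance of $\Phi_k$ once $k$ is large. By (H2) and (H3),
$$\lim_{k\to\infty}\limsup\Delta_r(h|_A,\xi)=0\quad\text{for each }r.\tag{5.4}$$

A direct computation gives, for $v\in B_x$,
$$\hat\xi_v+\tfrac\alpha2\mathfrak s(x)=\hat Y^x_{v-Nx}-S_t(x)+V_k(x)+\theta,$$
where
$$V_k:=\Phi_k-X_k-\tfrac\alpha2(\mathrm{Var}\,\Phi_k-k-\mathfrak s),\qquad e^{\alpha\theta}=(L/L')^d(n/t)^{3/2}\to(1+\delta)^{-d}(1+\tau)^{3/2}.$$
Note that $e^{\alpha V_k}M=e^{d\mathfrak s}M_k^\Phi$. The process of block maxima is
$$\eta^\xi:=\sum_x\delta_x\otimes\delta_{Y^{x,*}-S_t(x)+V_k(x)+\theta}\otimes\delta_{\Theta^x}.$$

Let $\mathcal G$ be the class of bounded, uniformly continuous functions $g(x,h,\phi)\ge0$ with the following properties. They depend on finitely many coordinates of $\phi$, have bounded first and second derivatives in $(h,\phi)$, and vanish unless $h\ge-\lambda$ and $x$ lies in a compact subset of the interior of $U$. Set
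$$\mathcal E_k(g,\kappa):=E\exp\Bigl\{-\int(1-e^{-g})\,e^{d\mathfrak s(x)}M_k^\Phi(dx)\,e^{-\alpha h}dh\,\kappa(d\phi)\Bigr\}.$$

**Lemma 5.2.** *Along a $(\pi,\tau)$-sequence, for fixed $k$ and $g\in\mathcal G$,*
$$Ee^{-\langle\eta^\xi,g\rangle}\to\mathcal E_k\bigl(g,(1+\delta)^{-d}\kappa_{\pi,\tau}\bigr).$$
*If $\kappa_{\pi,\tau}\ne0$, then the $M_k^\Phi$-masses of compact subsets of the interior of $U$ are tight in $k$.*

*Proof.* Given $X$ and $\Phi_k$, the expectation equals $\prod_x(1-\Psi(x,S_t(x)))$, where
$$\Psi(x,y):=E\bigl[1-e^{-g(x,\,Y^*-y+V_k(x)+\theta,\,\Theta)}\bigr]$$
and only $(Y^*,\Theta)$ is averaged. By (5.1), $\Psi\le\Xi\bar\Psi_\ell$ for a finite $\mathcal F_k$-measurable $\Xi$. In particular, $\max_x\Psi(x,S_t(x))\to0$ on $\mathcal A_q$.

Let $\omega(s):=s_+e^{-s^2\ell/(2t)}$. Substituting $h=Y^*-y+V_k+\theta$ in the integral $I_\Psi$ gives
$$I_\Psi(x)=\sqrt{2/\pi}\,e^{\alpha(V_k(x)+\theta)}\int e^{-\alpha h}dh\int\omega\Bigl(s+\frac{V_k(x)+\theta-h}{\sqrt\ell}\Bigr)\bigl(1-e^{-g(x,h,\phi)}\bigr)\,\pi_L(ds,d\phi).$$
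The functions $\omega$ are uniformly Lipschitz and bounded by $s_+$. By Lemma 5.1(a), $I_\Psi$ converges uniformly to
$$(1+\delta)^{-d}e^{\alpha V_k(x)}\int(1-e^{-g})\,e^{-\alpha h}dh\,\kappa_{\pi,\tau}(d\phi).$$
Proposition 3.2 and bounded convergence prove the first claim.

By Lemma 4.1(a), the number of points of $\eta^\xi$ above height zero is tight uniformly in $k$. The random means of the limiting Poisson counts are therefore tight, which is the second claim. ∎

### 5.3 Limit of the full process

**Proposition 5.3.** *Along a $(\pi,\tau)$-sequence, for all $g\in\mathcal G$,*
$$\lim_{k\to\infty}\limsup\bigl|Ee^{-\langle\eta_{N,r_N},g\rangle}-\mathcal E_k(g,\kappa_{\pi,\tau})\bigr|=0 .$$

*Proof.* We take limits along the sequence, and then let $k\to\infty$, $\epsilon\to0$, $R\to\infty$ and $\delta\to0$. An event is *negligible* if its probability vanishes in this iterated limit.

Let $\chi^\pm:\mathbb R\to[0,1]$ be smooth and non-decreasing, with $\chi^+$ rising from $0$ to $1$ on $[-2\epsilon,-\epsilon]$ and $\chi^-$ rising from $0$ to $1$ on $[\epsilon,2\epsilon]$. For $R$ so large that $g$ depends only on $\phi|_{\Lambda_R}$, put
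$$f^\pm(x,y):=g\bigl(x,\,y_0+\tfrac\alpha2\mathfrak s(x),\,y_0-y_\cdot\bigr)\prod_{0<|z|\le R}\chi^\pm(y_0-y_z).$$
Fix a compact neighborhood $U'$ of the spatial support of $g$ inside the interior of $U$. Call a site of $U'_N$ *high* if the normalized field there exceeds $-\lambda'$. Here $\lambda'=\lambda'(g,\mathfrak s)$ is chosen so that only high sites contribute below. The number of high sites is tight.

*Step 1: the field $h$.* At most $(C\delta+o(1))N^d$ sites of $U'_N$ lie within distance $R$ of $A^c$. By Lemma 4.1(b) and (c), off a negligible event none of them is high, and every high $R$-local maximum is an $r_N$-local maximum. By (H2), $h_{v+z}-m_N=\hat h_{v+z}+\frac\alpha2\mathfrak s(v/N)+o(1)$ for $|z|\le R$. So, off a negligible event,
$$f^-[h|_A]-o_P(1)\le\langle\eta_{N,r_N},g\rangle\le f^+[h|_A]+o_P(1).$$

*Step 2: comparison.* By (5.4) and Proposition 4.2, the difference $Ee^{-f^\pm[h|_A]}-Ee^{-f^\pm[\xi]}$ vanishes in the first two limits.

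*Step 3: the field $\xi$.* Off a negligible event, the following hold.

1. No high site is within distance $R$ of the complement of its block.
2. Any two high sites of one block are within distance $R$ of each other.
3. Each block containing a high site has $\Theta^x_z>2\epsilon$ for $0<|z|\le R$.

The first two follow from Lemma 4.1(b) and (c). By Lemma 5.2, the third fails with limiting probability at most
$$E\Bigl[1\wedge C\,M_k^\Phi(U'')\,\kappa_{\pi,\tau}\Bigl(\min_{0<|z|\le R}\phi_z\le3\epsilon\Bigr)\Bigr],$$
for a slightly larger compact set $U''$. By Lemma 5.1(c) and the tightness in Lemma 5.2, this tends to zero as $\epsilon\to0$, uniformly in $k$.

When 1–3 hold, the product of the cutoffs $\chi^\pm$ equals one at high block maximizers and zero at all other high sites. Hence $f^\pm[\xi]=\langle\eta^\xi,g\rangle+o_P(1)$.

Now apply Lemma 5.2. Removing the factor $(1+\delta)^{-d}$ costs at most $\sup_{y\ge0}|e^{-(1+\delta)^{-d}y}-e^{-y}|\le C\delta$. The quantity in the statement does not depend on $\epsilon$, $R$ or $\delta$, so the claim follows. ∎

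*Proof of Theorem 2.1 and of the first part of Theorem 2.4.* Fix a limit point $\pi$ of $\pi_L$. Every sequence $N\to\infty$ has a subsequence that is part of a $(\pi,0)$-sequence: choose it to grow fast enough. By Proposition 5.3, every limit point of $Ee^{-\langle\eta_{N,r_N},g\rangle}$ equals $\lim_k\mathcal E_k(g,\kappa_{\pi,0})$, and in particular the latter limit exists. So the Laplace functionals converge, to $\mathcal E(g)$ say.

A $(\pi,\tau)$-sequence exists for every limit point $\pi$ and every $\tau\ge0$. Therefore
$$\mathcal E(g)=\lim_{k\to\infty}\mathcal E_k(g,\kappa_{\pi,\tau})\quad\text{for all }\pi,\ \tau\text{ and all approximating sequences.}\tag{5.5}$$

By Lemma A.2, the maximum of $h-m_N$ over $Q_N'$ is tight for each closed cube $Q'\subset D$ of positive side. By Lemma 4.1(c), with high probability an $r_N$-local maximum at least as high lies within bounded distance of the maximizer. So $\mathcal E\not\equiv1$, and every $\kappa_{\pi,\tau}$ is non-zero. By Lemma 5.2, $M_k^\Phi$ then has subsequential limits in law.

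Let $\widetilde M$ be such a limit. In (5.5) take $1-e^{-g}=\psi(x)\chi(h)F(\phi)$, with each factor valued in $[0,1/2]$. The integral $\int\chi e^{-\alpha h}dh$ can be any positive number, so $\mathcal E$ determines the law of $\kappa_{\pi,\tau}(F)\widetilde M$.

Fixing $\pi,\tau$ shows that the law of $\widetilde M$ depends neither on the subsequence nor on the approximating sequence. These laws are consistent in $U$ and define $M^{\mathfrak C}$. They depend only on $\mathfrak C$, since $M_k^\Phi$ can be built from $\mathfrak C$ alone. The tightness of the maximum over every cube shows that $M^{\mathfrak C}$ has full support.

Next, fixing $\widetilde M\ne0$ shows that
$$\kappa_{\pi,\tau}=:c_\star\nu\quad\text{does not depend on }\pi\text{ or }\tau,\tag{5.6}$$
where $\nu$ is a probability measure. The measure $c_\star\nu$ depends only on $\mathfrak a$, since $\pi_L$ does.

Thus $\mathcal E$ is the Laplace functional of the claimed limit. Finally, $\mathcal G$ uniformly approximates every non-negative bounded test function that is Lipschitz for a product metric and supported over the interior of $U$. The number of points in its support is tight, and such functions determine convergence in law. ∎

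### 5.4 Extracting the cluster law

*Proof of Theorem 2.3.* Let $F\ge0$ be bounded and continuous, and let $\pi$ be a limit point of $\pi_L$. By (5.3) and (5.6),
$$\sqrt{2/\pi}\int_{s>0}s\,e^{-\tau s^2/2}F(\phi)\,d\pi=(1+\tau)^{-3/2}c_\star E_\nu F,\qquad\tau\ge0 .$$
Integrate against $\frac12\tau^{-1/2}d\tau$, using
$$\int_0^\infty s\,e^{-\tau s^2/2}\,\tau^{-1/2}d\tau=\sqrt{2\pi},\qquad\int_0^\infty(1+\tau)^{-3/2}\tau^{-1/2}d\tau=2 .$$
Since $\pi$ is carried by $\{s>0\}$, we get $\int F\,d\pi=c_\star E_\nu F$. This holds for every limit point, so $\int F\,d\pi_L\to c_\star E_\nu F$.

Let $\mu_r:=E[F(W);W\ge0\text{ on }\Lambda_r]$, which is non-increasing in $r$. By (5.2) and Lemma 5.1(b), for large $L$,
$$\sqrt{\log L}\ \mu_{dL}\le\int F\,d\pi_L\le\sqrt{\log L}\ \mu_{\delta L}+C\delta\|F\|_\infty .$$
Take $L=\lfloor r/d\rfloor$ in the first inequality and $L=\lceil r/\delta\rceil$ in the second. Letting $r\to\infty$ and then $\delta\to0$ gives $\sqrt{\log r}\,\mu_r\to c_\star E_\nu F$. The last assertion of the theorem is Lemma 5.1(c). ∎

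## 6. Cluster process, freezing and critical chaos

*Proof of Corollary 2.2.* Apply Lemma 4.1(a) with an exponent in $(\alpha,\beta)$. It shows that the sums are tight, and that sites with $|h_v-m_N|>\lambda$ contribute little when $\lambda$ is large, uniformly in $N$. By monotone convergence we may thus assume that $f$ has compact support.

Off the event in Lemma 4.1(c) with $r=R$, the sites above a fixed level form groups of diameter at most $R$ at mutual distance at least $N/R$. For large $N$, each group has an a.s. unique top, because $\mathfrak a>0$ off the origin. This top is its only $r_N$-local maximum. The sum therefore equals
$$\Bigl\langle\eta_{N,r_N},\ \sum_{|z|\le R}f\bigl(x,h-(\phi_z)_+\bigr)\Bigr\rangle+o_P(1).$$
Apply Theorem 2.1 and let $R\to\infty$. ∎

*Proof of Corollary 2.5.* Apply Corollary 2.2 to $f=\psi(x)e^{\beta(h-y)}$. Then use the Poisson Laplace functional together with
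$$\int(1-e^{-be^{\beta h}})\,e^{-\alpha h}dh=\alpha^{-1}\Gamma(1-\alpha/\beta)\,b^{\alpha/\beta}.$$
The limiting sum is a.s. finite and $Z$ has full support, so $c(\beta)<\infty$. ∎

*Proof of the second part of Theorem 2.4.* Let $\mathfrak K$ be the covariance of $X_\infty$. The kernel $\mathfrak C-\mathfrak K$ is smooth. On $U\times U$ it therefore has a real Fourier expansion $\sum r_{pq}\,e_p\otimes e_q$ with symmetric, rapidly decaying coefficients. Put
$$\mathfrak R_1:=\sum_p\Bigl(\sum_q|r_{pq}|\Bigr)e_p\otimes e_p,\qquad\mathfrak R_2:=\mathfrak R_1+\sum_{p,q}r_{pq}\,e_p\otimes e_q .$$
By diagonal dominance, these are covariances of smooth Gaussian fields $G_1,G_2$, which we take independent of everything else. On $U\times U$ we have $\mathfrak C+\mathfrak R_1=\mathfrak K+\mathfrak R_2$.

The field $h+G_1(\cdot/N)$ satisfies (H1)–(H3) in the interior of $U$ with this kernel. Both $\Phi_k+G_1$ and $X_k'+G_2$ are approximating sequences for it, where $X'$ is an independent copy of $X$. Write $\mathcal W(G):=e^{\alpha G-d\,\mathrm{Var}\,G}$. Since $e^{-\alpha X_k}M$ is independent of $X_k$ (Lemma A.3), the first part of the theorem gives
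$$\mathcal W(G_1)M^{\mathfrak C}\overset{\rm law}=\mathcal W(G_2)M .$$
By Lemma A.5, the critical chaos $\mathcal M$ with kernel $\mathfrak C$ satisfies the same identity.

It remains to cancel $G_1$. Fix a continuous $\psi\ge0$ supported in the interior of $U$. For $u\in C(U)$, set
$$H(u):=E\exp\Bigl\{-\int\psi\,e^{\alpha u-d\,\mathrm{Var}\,G_1}dM^{\mathfrak C}\Bigr\}-E\exp\Bigl\{-\int\psi\,e^{\alpha u-d\,\mathrm{Var}\,G_1}d\mathcal M\Bigr\}.$$
The two identities show that $EH(G_1+u)=0$ for all $u$. By the Cameron–Martin formula, $H(G_1)$ is orthogonal to all exponentials of linear functionals of $G_1$, and so vanishes a.s. The function $H$ is continuous and $0$ lies in the support of $G_1$, so $H(0)=0$. Since $\psi$ and $U$ are arbitrary, $M^{\mathfrak C}\overset{\rm law}=\mathcal M$. ∎

## Appendix A: Useful properties and bounds

**Lemma A.1** ([Aco, Theorem 1.1]). *For compact $U$ there are $c,C>0$ such that $P(\max_UX_t\ge m_{e^t}+y)\le Ce^{-cy}$ for all $t\ge1$ and $y\ge0$.*

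The cited theorem applies on each unit cube for large $t$, because $X_t$ has covariance $-\log(|x-x'|\vee e^{-t})+O(1)$ and $E(X_t(x)-X_t(x'))^2\le Ce^t|x-x'|$ for $|x-x'|\le e^{-t}$. Bounded $t$ only affects the constants.

**Lemma A.2** ([DRZ, Proposition 1.1 and Theorem 1.2]). *Let $Y$ be a centered Gaussian field on $Q_L$ with $|\mathrm{Cov}(Y_v,Y_w)-\ell+\log_+|v-w||\le K$, where $\ell=\log L$. With constants depending only on $K$ and $d$, the variable $\max Y-m_L$ is tight, and*
$$P(\max Y\ge m_L+y)\le Cy\,e^{-\alpha y-cy^2/\ell},\qquad y\ge1 .$$
*Consequently, $P(\max Y\ge\alpha\ell+y)\le C\bar\Psi_\ell(y)$ for all $y\in\mathbb R$ and all large $L$.*

**Lemma A.3** ([DRSV1]). *Almost surely, $M_s'$ converges vaguely to a non-negative Radon measure $M$ with full support and no atoms, while $e^{\alpha X_s-ds}dx\to0$.*

Writing $\alpha s-X_s$ as the sum of its value at time $k$ and its later increment, we see that $e^{-\alpha X_k}M$ is a function of $(X_s-X_k)_{s\ge k}$.

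**Lemma A.4** ([BL, Propositions 4.8 and 4.10]). *For a standard Brownian motion $B$ started at $\sigma$, let $p_T^\pm(\sigma,y)$ be the density of $B_T$ at $y$ on the event $\{B_u\ge\pm\zeta_T(u)\text{ for all }u\le T\}$. For $\sigma,y\ge1$ and $T>0$, we have $p^-_T(\sigma,y)\le C\sigma yT^{-3/2}$ and*
$$\Bigl|\frac{p_T^\pm(\sigma,y)}{\sqrt{2/\pi}\,\sigma y\,T^{-3/2}}-e^{-(\sigma-y)^2/(2T)}\Bigr|\le C(\sigma\wedge y)^{-2/5}+\frac{\sigma y}T .$$

These are the cited bridge bounds multiplied by the Gaussian density. For $\zeta(u)=u^{1/10}$, the functions $\rho(x)$ and $\tilde\rho(x)$ of [BL] are $O(x^{1/5})$ for $x\ge1$.

**Lemma A.5** ([DRSV2, JS, JSW]; see [Pow, Section 2]). *Let $\Phi$ be a centered Gaussian field whose covariance is $-\log|x-x'|$ plus a smooth function, and let $\Phi_\epsilon$ be its mollification at scale $\epsilon$. Then*
$$\sqrt{\tfrac\pi2\log(1/\epsilon)}\ e^{\alpha\Phi_\epsilon-d\,\mathrm{Var}\,\Phi_\epsilon}\,dx$$
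*converges vaguely in probability to a measure, the critical chaos of $\Phi$. For $\Phi=X_\infty$ this measure has the law of $M$.*

It is immediate from this definition that adding an independent smooth field $G$ multiplies the chaos by $e^{\alpha G-d\,\mathrm{Var}\,G}$.
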